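# The thick sandwich problem for anti-de Sitter and flat three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wheeler's thick sandwich conjecture predicts that a vacuum spacetime is determined by the metrics induced on two Cauchy surfaces. We prove it in dimension $2+1$, for non-positive cosmological constant and closed surfaces of genus at least two, when both surfaces are strictly convex in the same time direction. The region between them is the unique global maximizer of the Baierlein–Sharp–Wheeler action. We also show that two metrics are induced on convex Cauchy surfaces of one spacetime as soon as their simple length spectra are uniformly ordered. If their curvatures are separated, this condition is also necessary and the solution is unique. In particular, any two leaves of the constant curvature foliation parameterize the deformation space by a domain defined by Thurston's asymmetric metric. As an application, we extend Thurston's theorem on Lipschitz constants to diffeomorphisms between surfaces of variable negative curvature.

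## 1. Introduction

This paper studies the Dirichlet problem for the Einstein equation in dimension $2+1$: can one prescribe the geometry of space at two different times? We show that, as long as space is expanding, the two metrics determine the spacetime, and that its existence is governed by their length spectra.

### 1.1. Motivation and state-of-the-art

Mess [Mes] parameterized maximal globally hyperbolic anti-de Sitter three-manifolds by two copies of Teichmüller space. Krasnov and Schlenker [KS] found a second parameterization, by the metrics on the two Cauchy surfaces of curvature $-2$. Mazzoli, Seppi and Tamburelli [MST] showed that both come from a single para-hyperKähler structure.

The second parameterization answers a special case of an old question. Baierlein, Sharp and Wheeler [BSW, Whe] proposed that the intrinsic geometries of two Cauchy surfaces should determine the vacuum spacetime between them. This is the *thick sandwich conjecture*. In dimension $3+1$ only its infinitesimal version is known, locally and under non-degeneracy assumptions [BF].

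In dimension $2+1$ much is known when the two surfaces lie on opposite sides of the convex core, so that the region between them is convex. Existence is due to Diallo [Dia] and Tamburelli [Tam], and rigidity near the Fuchsian locus to Prosanov and Schlenker [PS]. Recently Prosanov, Schlenker and Smith [PSS] treated spacetimes with convex boundary and proved Mess' conjecture on bending laminations; see [DS] for a hyperbolic counterpart. The flat analogue concerns a future complete and a past complete spacetime with the same holonomy [Smi, FP]. One can also prescribe one metric together with half of the holonomy [TV, CS].

We treat the remaining convex case, that of two instants of the same expansion. To our knowledge it was open. It is the only case that occurs inside a single flat spacetime. It differs from the two-sided problem in two ways: the region between the surfaces is not convex, and the two metrics cannot be chosen independently.

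### 1.2. Sandwiches

Fix a closed oriented surface $\Sigma$ of genus at least two, and $\kappa\in\{0,-1\}$. A *spacetime* is an oriented, time-oriented, maximal globally hyperbolic Lorentzian three-manifold of constant curvature $\kappa$, whose Cauchy surfaces are identified with $\Sigma$ up to isotopy. Cauchy surfaces are always smooth and spacelike.

Let $n$ be the future unit normal of a Cauchy surface and $B=\nabla n$ its shape operator. The surface is *expanding* if $B$ is positive definite, and *contracting* if $B$ is negative definite. In both cases its induced metric $g$ has curvature $K_g<\kappa$. Smooth metrics with $K_g<\kappa$ will be called *admissible*.

**Definition.** A *sandwich* is the compact region between two disjoint expanding Cauchy surfaces $S_0$ and $S_1$, with $S_0$ in the past of $S_1$. Its *boundary metrics* are the induced metrics $g_0$ and $g_1$.

**Theorem A.** *Two sandwiches of curvature $\kappa$ whose boundary metrics are isotopic are isometric, compatibly with the markings. The same holds for the spacetimes containing them.*

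The two isotopies are independent, so no identification of $S_0$ with $S_1$ is part of the data. The contracting case follows by reversing time.

Some hypothesis on the shape operators is needed. In the Fuchsian spacetime $-dt^2+\cos^2(t)h$, the regions $-a\le t\le -b$ and $-a\le t\le b$ have the same boundary metrics for $0<b<a<\pi/2$.

### 1.3. The variational principle

A smooth path $(g_t)_{t\in[0,1]}$ of admissible metrics is *increasing* if $\dot g_t$ is positive definite. Up to a constant factor, its Baierlein–Sharp–Wheeler action is
$$\mathcal L(g_\bullet)=\int_0^1\!\!\int_\Sigma\sqrt{(\kappa-K_{g_t})\det(g_t^{-1}\dot g_t)}\;dA_{g_t}\,dt .$$
A foliation of a sandwich by expanding surfaces gives an increasing path, once the leaves are identified along the normal lines. Such foliations always exist (Proposition 2.6).

**Theorem B.** *Let $N$ be a sandwich. Every increasing path whose endpoints are isotopic to the boundary metrics of $N$ satisfies*
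$$\mathcal L(g_\bullet)\le\int_{S_1}\operatorname{tr}B\,dA-\int_{S_0}\operatorname{tr}B\,dA-2\kappa\operatorname{Vol}(N).$$
*Equality holds exactly for the paths given by foliations of $N$.*

### 1.4. Existence

Let $\ell_g(\gamma)$ be the length of the $g$-geodesic in the homotopy class $\gamma$. Set
$$\lambda(g_0,g_1)=\sup_\gamma\frac{\ell_{g_0}(\gamma)}{\ell_{g_1}(\gamma)},$$
where $\gamma$ ranges over non-trivial *simple* closed curves.

**Theorem C.** *Let $g_0$ and $g_1$ be admissible metrics.*

1. *If $\lambda(g_0,g_1)<1$, some spacetime contains expanding Cauchy surfaces with induced metrics isotopic to $g_0$ and $g_1$.*
2. *Suppose that $\max K_{g_0}<\min K_{g_1}$. Then such a spacetime exists if and only if $\lambda(g_0,g_1)<1$. The spacetime and the two surfaces are unique, and the surfaces bound a sandwich.*

In (1) the two surfaces may cross. Indeed the boundary metrics of a sandwich are related by a contracting diffeomorphism, and domination of length spectra does not provide one in general [GR].

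### 1.5. Parameterizations and Thurston's metric

Let $\mathcal M_\kappa$ be the deformation space of spacetimes, taken future complete when $\kappa=0$. Let $\mathcal T$ be the Teichmüller space of $\Sigma$. Each $M\in\mathcal M_\kappa$ contains a unique expanding Cauchy surface of any constant curvature $K<\kappa$ [BBZ]. Rescaling its metric gives a point $h_K(M)\in\mathcal T$. Recall that Thurston's asymmetric distance is $d_{Th}(h,h')=\log\lambda(h',h)$.

**Corollary D.** *For $K_0<K_1<\kappa$, the map $M\mapsto(h_{K_0}(M),h_{K_1}(M))$ is a mapping class group equivariant diffeomorphism from $\mathcal M_\kappa$ onto*
$$\Big\{(h_0,h_1)\in\mathcal T\times\mathcal T\ \Big|\ d_{Th}(h_1,h_0)<\tfrac12\log(K_0/K_1)\Big\}.$$

Thus Thurston's metric is the exact speed limit of the Einstein flow in Teichmüller space, when time is measured by curvature. The next consequence involves no Lorentzian geometry.

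**Corollary E.** *Let $g$ and $g'$ be negatively curved metrics on $\Sigma$, and let*
$$L>\max\Big\{\lambda(g',g),\ \sqrt{\max|K_g|/\min|K_{g'}|}\Big\}.$$
*Then there is an $L$-Lipschitz diffeomorphism $(\Sigma,g)\to(\Sigma,g')$ isotopic to the identity.*

For hyperbolic metrics, where $\lambda\ge1$, this recovers Thurston's theorem [Thu] that the infimal Lipschitz constant equals the length ratio. For other approaches in constant curvature see [GK, PW].

We do not treat positive cosmological constant, nor boundary surfaces with indefinite shape operator.

### 1.6. Outline of techniques and proofs

*A Hamilton–Jacobi function.* To each spacetime we attach a reference point $k(M)\in\mathcal T$, given by the third fundamental form of a surface of very negative constant curvature. An admissible metric $g$ and a point $k$ determine a spacetime, and we let $W(g,k)$ be the corresponding Einstein–Hilbert action. The inequality between mixed discriminants shows that
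$$G(k)=W(g_1,k)-W(g_0,k)$$
bounds the action of every increasing path from $g_0$ to $g_1$. Critical points of $G$ give spacetimes containing both metrics, and a sandwich gives the unique global minimum of $G$. This proves Theorems A and B.

The argument is modelled on Herglotz's proof of the rigidity of convex surfaces and on the monotonicity of Shi and Tam [ST]. Moncrief [Mon] used Hamilton–Jacobi theory for flat spacetimes in mean curvature time, and differences of energies appear in the work of Pan and Wolf [PW].

*The two geometries.* Section 2 isolates the four propositions that we need. Section 3 proves them for flat spacetimes, which serve as a toy model, and Section 4 proves them in anti-de Sitter geometry. One step there, Proposition 4.4, is an infinitesimal rigidity statement for the two-sided problem studied in [PSS]. We claim no priority for it, and include a proof to keep the paper self-contained.

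*Existence.* In Section 5 we show, using an inequality of Minsky, that a divergent sequence of solutions forces $\lambda(g_0,g_1)\to1$. A degree argument then gives Theorem C. Section 6 contains the proofs of the corollaries.

## 2. Preliminaries on convex Cauchy surfaces

### 2.1. Embedding data and constant curvature surfaces

By [Mes], a spacetime in $\mathcal M_\kappa$ is determined by its holonomy, and $\mathcal M_\kappa$ is a manifold of dimension $6|\chi(\Sigma)|$. The holonomy has trivial centralizer, so no non-trivial isometry preserves the marking. A flat spacetime containing an expanding surface is future complete.

The embedding data $(g,B)$ of a Cauchy surface satisfy
$$K_g=\kappa-\det B,\qquad d^\nabla B=0,\tag{GC}$$
and every solution with $B$ self-adjoint occurs in a unique spacetime. If the surface moves with velocity $fn$, then
$$\dot g=2f\,g(B\cdot,\cdot),\qquad \dot B=\nabla^2f-f(B^2-\kappa\mathbb 1).\tag{2.1}$$
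Conversely, if a family of solutions of (GC) satisfies (2.1) with $f>0$, then $-f^2dt^2+g_t$ has constant curvature $\kappa$.

**Theorem 2.1** ([BBZ]). *Let $M\in\mathcal M_\kappa$. The whole of $M$ if $\kappa=0$, and the past of the convex core if $\kappa=-1$, is foliated by expanding Cauchy surfaces $F_K$ of constant curvature $K\in(-\infty,\kappa)$. The parameter $K$ increases towards the future.*

Every expanding Cauchy surface lies in the foliated region. Indeed, for $\kappa=-1$ its future is convex and contains the core, and strict convexity prevents it from touching the core. By (2.1) and the maximum principle, the linearization of the equation $\det B=\kappa-K$ is invertible. Hence $F_K$ depends smoothly on $M$.

**Lemma 2.2.** *An expanding Cauchy surface $S$ whose curvature takes values in $[a,b]$ lies between $F_a$ and $F_b$.*

*Proof.* At a point of $S$ where the leaf parameter is maximal, $S$ touches a leaf $F_K$ from the past. There $0<B_S\le B_{F_K}$, so $K\le b$ by (GC). The minimum is treated in the same way. ∎

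Fix a *reference curvature* $K_*<\kappa$. Let $(I_*,B_*)$ be the embedding data of $F_*=F_{K_*}$, and let $I\!I\!I_*=I_*(B_*\cdot,B_*\cdot)$. Put
$$b_*=\frac{B_*}{\sqrt{\kappa-K_*}},\qquad h=|K_*|\,I_*,\qquad k=h(b_*\cdot,b_*\cdot).$$
Then $\det b_*=1$, both $h$ and $k$ are hyperbolic, and $k$ is a constant multiple of $I\!I\!I_*$. We write $h(M),k(M)\in\mathcal T$ for their classes. The existence and uniqueness of minimal Lagrangian maps takes the following form.

**Theorem 2.3** ([Lab, Scn]; see [BMS]). *The map $M\mapsto(h(M),k(M))$ is a homeomorphism $\mathcal M_\kappa\to\mathcal T\times\mathcal T$. The identity of $\Sigma$ is harmonic from the conformal structure of $h(b_*\cdot,\cdot)$ to $h$.*

### 2.2. Spaces of isometric embeddings

For an admissible metric $g$, let $\mathcal B(g)$ be the set of positive definite self-adjoint solutions $B$ of (GC). Each of them defines a spacetime, so we obtain a map $k:\mathcal B(g)\to\mathcal T$.

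**Lemma 2.4.** *For a smooth finite-dimensional family $(g_s)$ of admissible metrics, the set $\{(s,B)\mid B\in\mathcal B(g_s)\}$ is a smooth manifold. The projection to $s$ is a submersion with fibers of dimension $3|\chi(\Sigma)|$.*

*Proof.* The Gauss equation is algebraic in $B$. Its linearization says that $g(\dot B\cdot,\cdot)$ is trace-free for $g(B\cdot,\cdot)$, hence is the real part of a quadratic differential for that conformal structure. On such tensors $d^\nabla$ is a real-linear Cauchy–Riemann operator of index $3|\chi(\Sigma)|$. Its adjoint is a Cauchy–Riemann operator on a line bundle of negative degree, and so is injective by the similarity principle. The implicit function theorem and elliptic regularity conclude. ∎

Let $J$ be the complex structure of $g$. For $\kappa=-1$, the left and right hyperbolic metrics of the spacetime are $g((\mathbb 1\pm JB)\cdot,(\mathbb 1\pm JB)\cdot)$, by [KS].

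**Theorem 2.5** (Trapani–Valli [TV] for $\kappa=0$, see also [Smi]; Chen–Schlenker [CS] for $\kappa=-1$). *For every admissible $g$, the following map $\mathcal B(g)\to\mathcal T$ is a bijection:*
$$B\mapsto[g(B\cdot,B\cdot)]\quad(\kappa=0),\qquad B\mapsto[g((\mathbb 1+JB)\cdot,(\mathbb 1+JB)\cdot)]\quad(\kappa=-1).$$

By Lemma 2.4 and invariance of domain, it is a homeomorphism.

### 2.3. Mixed discriminants and the Schläfli formula

For endomorphisms of a plane, set $D(A,B)=\frac12(\operatorname{tr}A\operatorname{tr}B-\operatorname{tr}AB)$. This is the polarization of the determinant. If $A$ and $B$ are self-adjoint and positive definite, then $D(A,B)=\frac12\det B\operatorname{tr}(B^{-1}A)$. Therefore
$$D(A,B)\ge\sqrt{\det A\det B},\tag{2.2}$$
with equality exactly when $A$ and $B$ are proportional.

Let $k$ be a hyperbolic metric and $b$ a self-adjoint Codazzi tensor for $k$. The expression
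$$P_b(\dot k)=\int_\Sigma D(k^{-1}\dot k,b)\,dA_k$$
vanishes on Lie derivatives of $k$, so it defines a covector $P_b\in T^*_k\mathcal T$. We will use that
$$P_b=0\ \Longrightarrow\ b=u\mathbb 1-\nabla^2u\ \text{ for some function }u.\tag{2.3}$$
Indeed, solve $2u-\Delta u=\operatorname{tr}b$. Then $\tau=b-(u\mathbb 1-\nabla^2u)$ is trace-free and Codazzi, and $\dot k=k(\tau\cdot,\cdot)$ gives $P_b(\dot k)=-\frac12\|\tau\|^2_{L^2}$.

Finally, consider a family of metrics of constant curvature $\kappa$ on $\Sigma\times[0,1]$, with spacelike boundary. Let $(g,B)$ and $(g',B')$ be the embedding data of the past and future boundaries. The first variation of the Einstein–Hilbert action, or Schläfli formula [RS], reads
$$\frac{d}{ds}\Big(\int\operatorname{tr}B\,dA_g-\int\operatorname{tr}B'\,dA_{g'}+2\kappa\operatorname{Vol}\Big)=\int D(g^{-1}\dot g,B)\,dA_g-\int D(g'^{-1}\dot g',B')\,dA_{g'}.\tag{2.4}$$

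### 2.4. Four key statements

The next four propositions are proved in Section 3 for $\kappa=0$ and in Section 4 for $\kappa=-1$.

**Proposition 2.6.** *Every sandwich has a smooth foliation by expanding Cauchy surfaces that includes $S_0$ and $S_1$.*

By (2.1), the flow along the normal lines of this foliation identifies $S_0$ with $S_1$ in such a way that
$$g_0\le c^2g_1\quad\text{for some }c<1.\tag{2.5}$$
In particular $\lambda(g_0,g_1)<1$. This monotonicity of lengths is used extensively by Belraouti [Bel].

**Proposition 2.7.** *If $K_*<K_g<\kappa$, then $k:\mathcal B(g)\to\mathcal T$ is a diffeomorphism.*

We denote its inverse by $k\mapsto B(g,k)$, and the corresponding spacetime by $M(g,k)$. By Lemma 2.4, both depend smoothly on $k$ and on $g$ in smooth families.

**Proposition 2.8.** *There is a function $W(g,k)$, defined for $K_*<K_g<\kappa$ and $k\in\mathcal T$, smooth in smooth families and invariant under isotopies of $g$, with the following properties.*

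1. *Its derivative in $g$ is $\partial_gW(\dot g)=\int_\Sigma D(g^{-1}\dot g,B(g,k))\,dA_g$.*
2. *If $\partial_kW(g_0,k)=\partial_kW(g_1,k)$, then $M(g_0,k)=M(g_1,k)$.*

**Proposition 2.9.** *For each $K_1<\kappa$ there is $C>0$ with the following property. If an expanding Cauchy surface of $M$ has induced metric $g$ with $K_g\le K_1$, then every closed curve $c$ on $F_*$ satisfies*
$$\ell_g([c])\le \operatorname{Length}_{I_*}(c)+C\operatorname{Length}_{I\!I\!I_*}(c).$$

## 3. The toy model: flat spacetimes

Let $\kappa=0$. The universal cover of $M$ is a convex domain in $\mathbb R^{2,1}$. The Gauss map of an expanding Cauchy surface is an isometry from the lift of $g(B\cdot,B\cdot)$ onto the hyperboloid $\mathbb H^2$. So this metric represents the linear holonomy, which is $k(M)$. The inverse $X:\mathbb H^2\to\mathbb R^{2,1}$ of the Gauss map satisfies $dX=b$, where $b=B^{-1}$ is a Codazzi tensor of $\mathbb H^2$.

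*Proof of Proposition 2.6 (flat case).* Let $X_0,X_1$ parameterize the lifts of $S_0,S_1$ in this way, and set $X_t=(1-t)X_0+tX_1$. These maps are equivariant and $dX_t=(1-t)b_0+tb_1$ is positive definite, so they define expanding surfaces. The normal velocity at $n\in\mathbb H^2$ is $-\langle X_1(n)-X_0(n),n\rangle$. It is positive, because $X_1(n)$ lies in the future of every support plane of the lift of $S_0$. ∎

*Proof of Proposition 2.7 (flat case).* By Theorem 2.5 it suffices to show that $dk$ is injective. A variation $\dot B$ changes the flat connection of $T\Sigma\oplus\mathbb Rn$ by a closed form with values in $\mathfrak{so}(2,1)\cong\mathbb R^{2,1}$. Up to sign this form is $J\dot B$.

If $dk(\dot B)=0$, then $J\dot B$ is the differential of a section $Y+\varphi n$. Taking the normal component and the trace gives
$$BY+\operatorname{grad}\varphi=0,\qquad \operatorname{div}Y+\varphi\operatorname{tr}B=\operatorname{tr}(J\dot B)=0.$$
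Hence $\int g(B^{-1}\operatorname{grad}\varphi,\operatorname{grad}\varphi)+\varphi^2\operatorname{tr}B=0$. So $\varphi$, $Y$ and $\dot B$ all vanish. ∎

*Proof of Proposition 2.8 (flat case).* Define $W(g,k)=\int_\Sigma\operatorname{tr}B(g,k)\,dA_g$, and represent $k$ by $g(B\cdot,B\cdot)$. Differentiating this relation gives
$$\operatorname{tr}(Bk^{-1}\dot k)=\operatorname{tr}(g^{-1}\dot gB)+2\operatorname{tr}\dot B.$$
Since $dA_k=\det B\,dA_g$ and $B/\det B=(\operatorname{tr}b)\mathbb 1-b$, we obtain
$$\dot W=\int_\Sigma D(g^{-1}\dot g,B)\,dA_g+P_b(\dot k).$$
This proves (1).

Under the hypothesis of (2), formula (2.3) gives $b_1-b_0=u\mathbb 1-\nabla^2u$. This tensor is the differential of $n\mapsto u(n)n-\operatorname{grad}u$, a map that is equivariant under the linear holonomy. After a translation, $X_0$ and $X_1$ therefore have the same affine holonomy, and the two spacetimes coincide. ∎

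*Proof of Proposition 2.9 (flat case).* Take $C>|K_1|^{-1/2}$. The surface at distance $C$ in the future of $F_*$ has shape operator $B_*(\mathbb 1+CB_*)^{-1}<C^{-1}\mathbb 1$. So it is expanding and its curvature is larger than $K_1$. By Lemma 2.2 it lies in the future of the given surface. Its metric is $I_*((\mathbb 1+CB_*)\cdot,(\mathbb 1+CB_*)\cdot)$, and (2.5) concludes. ∎

## 4. The general case: anti-de Sitter spacetimes

Let $\kappa=-1$.

### 4.1. The projective model

We recall some standard facts from [Mes, BS]. Let $V=\mathbb R^{2,2}$, and write $\nu(x)=\sqrt{-\langle x,x\rangle}$ and $L_z=-\langle z,\cdot\rangle$. Anti-de Sitter space is the quadric $\{\nu=1\}$, and $\Gamma=\pi_1(\Sigma)$ acts linearly on $V$ through the holonomy.

There is a $\Gamma$-invariant Lipschitz circle $\Lambda$ of null rays. In the projectivized null cone $\mathbb{RP}^1\times\mathbb{RP}^1$ it is the graph of a homeomorphism. The universal cover of $M$ is
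$$\Omega=\{x\mid\nu(x)=1,\ L_x>0\text{ on }\Lambda\}.$$
The convex hull $\mathcal C$ of $\Lambda$ lies in $\Omega$ and covers the convex core. Fix $o\in\mathcal C$. Then $\Omega\cup\Lambda$ projects into the affine chart $\mathbb A=\{L_o=1\}$. We identify subsets of $\Omega$ with the cones they span, and with their images in $\mathbb A$.

A *lens* is the region $Q$ between an expanding and a contracting Cauchy surface. Its lift $\widetilde Q$ is convex and contains $\mathcal C$ in its interior, and $\widetilde Q\cup\Lambda$ is a compact convex body of $\mathbb A$. Every compact subset of $M$ lies in the interior of a lens.

If $S$ is expanding, the normal flow is non-singular up to time $\pi/2$. It reaches a contracting Cauchy surface $S^\dagger$, the *dual* of $S$. This surface consists of the normal vectors $n_p$, and its embedding data are $(g(B\cdot,B\cdot),-B^{-1})$.

### 4.2. Concave functions and foliations

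A function on a cone of $V$ is *strongly concave* if it is smooth, homogeneous of degree one, and its Hessian at each point $x$ is negative definite on $V/\mathbb Rx$.

**Lemma 4.1.** *Let $S$ be an expanding Cauchy surface in the interior of a lens $Q$. There is a $\Gamma$-invariant strongly concave function $\Phi_S$ on $\widetilde Q$ that is positive in the future of $\widetilde S$ and negative in its past.*

*Proof.* Take a larger lens, and let $\Theta$ be the power $-1/4$ of Vinberg's characteristic function [Vin] of the cone over its lift. Then $\Theta$ is invariant, positive and strongly concave on $\widetilde Q$.

Let $d$ be the signed distance to $\widetilde S$, positive in the future, and set $\varphi=\nu\,(d-d^2)$. Along $\widetilde S$, the Hessian of $\varphi$ is the direct sum of $-g(B\cdot,\cdot)$ on the tangent plane and $-2$ on the normal line. So $\varphi$ is strongly concave, and has the sign of $d$, on a collar $\{|d|\le\delta\}$.

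Choose a smooth convex function $\chi\ge0$ that vanishes exactly on $(-\infty,0]$, and put
$$E(x)=\int_{\widetilde S}\Theta(x)\,\chi\Big(\frac{-L_{n_p}(x)}{\Theta(x)}\Big)\,dA(p).$$
As $p$ diverges, $n_p$ diverges in $V$ and accumulates projectively on $\Lambda$. Thus $L_{n_p}(x)\to+\infty$ locally uniformly in $x$, and $E$ is smooth.

The function $(r,\theta)\mapsto\theta\chi(r/\theta)$ is convex and non-increasing in $\theta$, so $E$ is convex. The planes $\{L_{n_p}=0\}$ are the support planes of the future of $\widetilde S$. Hence $E$ vanishes on the closed future of $\widetilde S$ and is positive in its past.

Let $\Psi=c\,\Theta-AE$. By cocompactness we may choose first $c>0$ small and then $A$ large, so that $\Psi<\varphi$ on the boundary of the collar and $\Psi<0$ in the past of the collar. On $\widetilde S$ we have $\Psi>0=\varphi$. Define $\Phi_S=\Psi$ outside the collar, and inside it set
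$$\Phi_S=\Theta\,\min\nolimits_\epsilon(\varphi/\Theta,\Psi/\Theta),$$
where $\min_\epsilon$ is the usual concave regularization of the minimum. The Hessian of $\Phi_S$ is bounded above by a convex combination of those of $\varphi$ and $\Psi$, plus $O(\epsilon)$. For small $\epsilon$, the function $\Phi_S$ has all the required properties. ∎

Note that $\Phi_S=\varphi$ near $\widetilde S$. Reversing time gives the same statement for contracting surfaces.

*Proof of Proposition 2.6 (anti-de Sitter case).* Take a lens containing the sandwich $N$ in its interior, and write $\Phi_i=\Phi_{S_i}$. On $\widetilde N$ we have $\Phi_0\ge0\ge\Phi_1$ and $\Phi_0-\Phi_1>0$. The function $\Phi_0/(\Phi_0-\Phi_1)$ descends to $N$. Its level set at $t\in[0,1]$ is the zero set of the strongly concave function $\Phi_t=(1-t)\Phi_0+t\Phi_1$.

Let $x$ be such a zero. By concavity and homogeneity, the linear form $d_x\Phi_t$ is at least $\Phi_t$ on the lens. It is therefore positive on the lift of a Cauchy surface lying slightly in the future of $S_1$. Every causal geodesic through $x$ meets this surface, so the plane $\ker d_x\Phi_t$ is spacelike and $\Phi_t$ increases towards the future at $x$.

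The level sets are thus closed spacelike surfaces foliating $N$. They are expanding by strong concavity. ∎

**Lemma 4.2.** *Let $Q$ be a lens. The outer unit normals of the support planes of $\widetilde Q\cup\Lambda\subset\mathbb A$ at points of $\Lambda$ form a set of measure zero in the sphere.*

*Proof.* Suppose that $L_z$ is non-zero, non-negative on $\widetilde Q$, and vanishes at $\xi\in\Lambda$. Along the unit speed ray $x(t)\subset\mathcal C$ from $o$ to $\xi$, we have $L_z(x(t))=e^{-t}L_z(o)$.

Choose $\gamma_j\in\Gamma$ so that $\gamma_j^{-1}x(j)$ stays in a compact subset of $\mathcal C$. The forms $L_z\circ\gamma_j$ are non-negative on $\widetilde Q$, and they tend to zero at points which stay in a compact subset of its interior. Hence $\gamma_j^{-1}z\to0$, and $z$ is null.

Write $[z]=(a,b)\in\mathbb{RP}^1\times\mathbb{RP}^1$, and let $\Lambda$ be the graph of $\phi$. At $(x,\phi(x))$, the form $L_z$ is proportional to $\det(a,x)\det(b,\phi(x))$. This changes sign at $x=a$ unless $b=\phi(a)$. So $[z]\in\Lambda$, and the normals in question lie in a smooth image of a Lipschitz curve. ∎

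### 4.3. An inequality for closed convex surfaces

Let $Y$ be a smooth closed surface of positive curvature $K_Y$ in Euclidean three-space, enclosing the origin. Let $y$ be the position vector, and $\varrho$ the distance from the origin to the tangent plane. The formula
$$\partial_vv'=\nabla_vv'-a(v,v')\,y$$
defines a torsion-free connection $\nabla$ and a Riemannian metric $a$ on $Y$. We use $a$ for norms and traces, and the measure $m=K_Y\varrho^{-3}dA$ for integrals.

For a field $w$ of covectors of the ambient space along $Y$, let $\sigma_w$ be the symmetric part of $(v,v')\mapsto(\partial_vw)(v')$ on $TY$. The next lemma is a variation on Hilbert's proof of Minkowski's quadratic inequality.

**Lemma 4.3.** *For every closed disc $U\subset Y$ and every $w$,*
$$\inf_{L\text{ linear}}\|w(y)-L\|_{L^2(U)}\le C\,\|\sigma_w\|_{L^2(Y)}.$$
*The constant $C$ depends only on $U$, not on the rest of $Y$. It stays bounded under small smooth perturbations of $U$.*

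*Proof.* If $\eta=w|_{TY}$, then $\sigma_w=\operatorname{sym}\nabla\eta+w(y)\,a$.

For a function $\varphi$ on $Y$, let $w_\varphi$ be the field with $w_\varphi|_{TY}=d\varphi$ and $w_\varphi(y)=\varphi$. The covector $\partial_vw_\varphi$ annihilates $y$. Its restriction to $TY$ is $\alpha(v,\cdot)$, where $\alpha=\nabla d\varphi+\varphi a$. Since $dw_\varphi$ is closed, $\alpha$ is a Codazzi tensor for $\nabla$.

The area form $\mu=\varrho\,dA$ is $\nabla$-parallel, and $m=(\det_\mu a)\mu$. Hence $D(\alpha,\operatorname{sym}\nabla\eta)\,m$ is an exact form. Writing $\mathsf P\varphi=\operatorname{tr}\alpha$, we get
$$2\int D(\alpha,\sigma_w)\,dm=\int w(y)\,\mathsf P\varphi\,dm.\tag{4.1}$$

Taking $w=w_{\varphi'}$ shows that the elliptic operator $\mathsf P$ is symmetric. Taking $w=w_\varphi$, and using $|\alpha|^2=(\operatorname{tr}\alpha)^2-2D(\alpha,\alpha)$, gives
$$\|\alpha\|^2=\|\mathsf P\varphi\|^2-\int\varphi\,\mathsf P\varphi\,dm.\tag{4.2}$$
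In particular, the kernel of $\mathsf P$ consists of the linear functions.

Let $\psi$ be smooth, supported in $U$, and orthogonal to the linear functions. Solve $\mathsf P\varphi=\psi$. The Poincaré inequality on $U$, applied to $w_\varphi$, gives a linear function $L$ with $\|\varphi-L\|_{L^2(U)}\le C_U\|\alpha\|$. By (4.2),
$$\|\alpha\|^2\le\|\psi\|^2+C_U\|\alpha\|\,\|\psi\|,$$
so $\|\alpha\|\le(1+C_U)\|\psi\|$. Now (4.1) yields
$$\Big|\int w(y)\,\psi\,dm\Big|\le(1+C_U)\|\psi\|\,\|\sigma_w\|.$$
The lemma follows by duality. ∎

### 4.4. Rigidity of lenses

We transfer the problem to Euclidean space by the infinitesimal Pogorelov map, following the strategy of Schlenker [Sch].

**Proposition 4.4.** *Consider a smooth family of anti-de Sitter metrics on a lens $Q$. If the induced metric on $\partial Q$ is constant to first order, then so is the shape operator of $\partial Q$.*

*Proof.* Let $Z$ be the derivative of the developing map, viewed as a vector field on $\widetilde Q$. Define a one-form on the cone by $\zeta_x=\nu(x)\langle Z(x/\nu(x)),\cdot\rangle$, and let $\sigma$ be its symmetrized derivative.

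Since $\zeta$ is homogeneous of degree one and $\zeta_x(x)=0$, the tensor $\sigma$ is homogeneous of degree zero and $\sigma_x(x,\cdot)=0$. On the quadric it is half the variation of the metric. So $\sigma$ is $\Gamma$-invariant and vanishes on the tangent planes of $\partial\widetilde Q$. Put $w=\zeta|_{T\mathbb A}$ and take $o$ as the origin of $\mathbb A$. Then $\sigma_w$ is the restriction of $\sigma$, on any surface in $\widetilde Q\subset\mathbb A$.

*Step 1: approximation by closed surfaces.* Let $S$ and $S'$ be the boundary components of $Q$. Apply Lemma 4.1 in a larger lens, and set
$$\Phi=\frac{\Phi_S\,\Phi_{S'}}{\Phi_S+\Phi_{S'}}.$$
This function is invariant and strongly concave on $\widetilde Q$. It is positive in the interior, and vanishes on $\partial\widetilde Q$ with non-zero differential. By cocompactness $\Phi\le C\nu$, so in the chart $\mathbb A$ it tends to zero at $\Lambda$.

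For $0<\epsilon<\Phi(o)$, the level set $Y_\epsilon=\{\Phi=\epsilon\}\subset\mathbb A$ is therefore a smooth closed surface of positive curvature enclosing $o$. As $\epsilon\to0$, it converges smoothly to $\partial\widetilde Q$ away from $\Lambda$.

*Step 2: a uniform bound.* At $x\in Y_\epsilon$ we have $y=x-o$ and $d_x\Phi(y)=\epsilon-d_x\Phi(o)$. Thus, on $T_xY_\epsilon$,
$$-\operatorname{Hess}_x\Phi=\big(d_x\Phi(o)-\epsilon\big)\,a.$$
By invariance, homogeneity and cocompactness, there is $C$ such that
$$|\sigma_x(v,v)|\le-C\,\nu(x)\operatorname{Hess}_x\Phi(v,v),\qquad d_x\Phi(z)\le C\,\frac{L_x(z)}{\nu(x)}$$
for all $x\in\widetilde Q$, $v\in V$ and $z\in\mathcal C$. For the second inequality, we may take $x$ in a compact set, and use that $L_x$ is positive on the compact set $\mathcal C\cup\Lambda\subset\mathbb A$.

Take $z=o$, and note that $L_x(o)=1$ on $\mathbb A$. We obtain $|\sigma(v,v)|\le C^2a(v,v)$ on $TY_\epsilon$, uniformly in $\epsilon$.

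*Step 3: $\|\sigma_w\|_{L^2(Y_\epsilon)}\to0$.* For small $\epsilon$, the function $\varrho$ is bounded below. So $m$ is at most a constant times the pull-back of spherical area by the Gauss map.

Given $\delta>0$, Lemma 4.2 provides a compact subsurface of $\partial\widetilde Q$ whose Gauss image has area larger than $4\pi-\delta$. On the corresponding part of $Y_\epsilon$, the tensor $\sigma_w$ tends uniformly to zero. For small $\epsilon$ the rest of $Y_\epsilon$ has measure $O(\delta)$, and $\sigma_w$ is bounded there by Step 2. This proves the claim.

*Step 4: conclusion.* Let $U\subset\partial\widetilde Q$ be a closed disc. Apply Lemma 4.3 to its radial projections onto $Y_\epsilon$ and let $\epsilon\to0$. It follows that $w(y)$ is linear on $U$.

Subtracting a constant covector from $w$, we may assume that $w(y)=0$ on $U$. Extend $w$ homogeneously, with degree one, to the cone over $U$ with vertex $o$. Its symmetrized derivative annihilates $y$ and vanishes on $TU$, so it vanishes identically.

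The original $w$ therefore agrees on $U$ with a Euclidean Killing form. Equivalently, $\zeta_x=\omega(x,\cdot)$ on $U$ for a constant $\omega\in\Lambda^2V^*$. So $Z$ agrees on $U$ with a Killing field of anti-de Sitter space, and $\dot B=0$ on $U$. ∎

### 4.5. The action

*Proof of Proposition 2.7 (anti-de Sitter case).* For $B\in\mathcal B(g)$, consider the lens bounded by the corresponding surface $S$ and by $F_*^\dagger$. It depends smoothly on $B$, and the metric of $F_*^\dagger$ is a fixed multiple of $k$.

If $dk(\dot B)=0$, we can parameterize $F_*^\dagger$ so that its metric is constant to first order. Proposition 4.4 then gives $\dot B=0$. By Lemma 2.4, $k$ is a local diffeomorphism.

Since $K_*<K_g$, Lemma 2.2 places $F_*$ in the past of $S$. By (2.5) we have $\ell_{I_*}\le\ell_g$, so $h(M)$ stays in a compact subset of $\mathcal T$. If $k(M)$ also stays in a compact set, then so does $M$ by Theorem 2.3, and so does $B$ by Theorem 2.5. Thus $k$ is a proper local diffeomorphism between two cells, hence a diffeomorphism. ∎

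*Proof of Proposition 2.8 (anti-de Sitter case).* Let $Q$ be the lens between $S$ and $F_*^\dagger$ in $M(g,k)$. Define
$$W(g,k)=\int_S\operatorname{tr}B\,dA-\int_{F_*^\dagger}\operatorname{tr}B\,dA-2\operatorname{Vol}(Q).$$
The embedding data of $F_*^\dagger$ are $(ck,-b)$. Here $b=B_*^{-1}$ is positive definite, and the constants $c$ and $\det b$ depend only on $K_*$. By (2.4),
$$\dot W=\int_\Sigma D(g^{-1}\dot g,B)\,dA_g+c\,P_b(\dot k).$$
This proves (1).

Under the hypothesis of (2), formula (2.3) gives $b_1-b_0=u\mathbb 1-\nabla^2u$. At a positive maximum of $u$ we would have $b_1>b_0$, which contradicts $\det b_1=\det b_0$. A negative minimum is excluded in the same way. So $b_0=b_1$, and the two spacetimes contain Cauchy surfaces with the same embedding data. ∎

*Remark.* When $K_*=-2$ and $S=F_*$, the expression defining $W$ equals twice the area of the maximal surface, up to an additive constant. In this sense $W$ extends the para-Kähler potential of [MST].

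*Proof of Proposition 2.9 (anti-de Sitter case).* Let $x,x'$ be points on the lift $\widetilde S$ of the given surface. Choose a timelike plane containing the spacelike segment between them. In Fermi coordinates around this segment, the plane has metric $-dt^2+\cos^2(t)\,dr^2$. It meets $\widetilde S$ in a graph over the segment. Hence the intrinsic distance from $x$ to $x'$ is at most $\operatorname{arccosh}(-\langle x,x'\rangle)$.

The spectral radius of $\gamma\in\Gamma$ on $V$ is $\exp\frac12(\ell_l(\gamma)+\ell_r(\gamma))$, where $\ell_l$ and $\ell_r$ are the lengths for the left and right metrics. Taking $x'=\gamma^jx$ and letting $j\to\infty$, we get
$$\ell_g(\gamma)\le\tfrac12\big(\ell_l(\gamma)+\ell_r(\gamma)\big).$$
The left and right metrics are $I_*((\mathbb 1\pm JB_*)\cdot,(\mathbb 1\pm JB_*)\cdot)$. The statement follows with $C=1$. ∎

## 5. Uniqueness and existence

From now on $\kappa$ is either $0$ or $-1$. In each argument we choose $K_*$ below the curvatures of all the metrics involved, and we set
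$$G(k)=W(g_1,k)-W(g_0,k).$$

### 5.1. The calibration

Let $(g_t)$ be an increasing path whose endpoints are isotopic to $g_0$ and $g_1$. By Proposition 2.8(1), inequality (2.2) and the Gauss equation, every $k\in\mathcal T$ satisfies
$$G(k)=\int_0^1\!\!\int_\Sigma D\big(g_t^{-1}\dot g_t,\,B(g_t,k)\big)\,dA_{g_t}\,dt\ \ge\ \mathcal L(g_\bullet).\tag{5.1}$$
Equality holds exactly when $g_t^{-1}\dot g_t=2f_tB(g_t,k)$ for positive functions $f_t$.

**Proposition 5.1.** *Let $N\subset M$ be a sandwich with boundary metrics $g_0,g_1$. Fix a foliation as in Proposition 2.6, and take $K_*$ below the curvatures of its leaves. Then $k(M)$ is the unique global minimum point of $G$, and it is non-degenerate.*

*Proof.* Let $(g_t,B_t)$ be the embedding data of the leaves, identified along the normal lines, so that $g_t^{-1}\dot g_t=2f_tB_t$ with $f_t>0$. By Proposition 2.7, $B_t=B(g_t,k(M))$.

The tensors $B_t$ and $B(g_t,k)$ have the same determinant. Therefore
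$$2D\big(B_t,B(g_t,k)\big)-2\det B_t=-\det\big(B(g_t,k)-B_t\big).$$
The identity in (5.1) then gives
$$G(k)-G(k(M))=-\int_N\det\big(B(g_t,k)-B_t\big)\,d\mathrm{vol}.$$
By (2.2), the right-hand side is positive unless $B(g_t,k)=B_t$ for all $t$. In that case $k=k(M)$.

The Hessian of $G$ at $k(M)$ in a direction $\dot k\ne0$ is $-2\int_N\det\dot B_t\,d\mathrm{vol}$. Here $\dot B_t$ is non-zero by Proposition 2.7, and $\operatorname{tr}(B_t^{-1}\dot B_t)=0$. So $\det\dot B_t$ is negative wherever $\dot B_t\neq0$, and the Hessian is positive definite. ∎

*Proof of Theorem A.* Let $N\subset M$ and $N'\subset M'$ be the two sandwiches, and choose $K_*$ suitable for both. They define the same function $G$. By Proposition 5.1, $k(M)=k(M')$.

By Proposition 2.7, the surfaces $S_i$ and $S_i'$ then have isotopic embedding data, for $i=0,1$. For each $i$, there is thus a marked isometry $M\to M'$ taking $S_i$ to $S_i'$. A marked isometry is unique, so the two coincide and take $N$ to $N'$. ∎

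*Proof of Theorem B.* Let $M$ be the spacetime containing $N$. By the definition of $W$, the right-hand side of the inequality in the statement is $G(k(M))$. So the inequality is (5.1), and foliations of $N$ give equality.

Conversely, suppose that equality holds, and let $B_t=B(g_t,k(M))$. Then $\dot g_t=2f_t\,g_t(B_t\cdot,\cdot)$ with $f_t>0$. Moving the surface inside $M(g_t,k(M))$ with normal velocity $f_t$ produces this same variation of the metric, and no variation of $k$. Since $dk$ is injective on $T\mathcal B(g_t)$, it also produces the same variation of $B_t$.

Hence (2.1) holds, and $-f_t^2dt^2+g_t$ is a sandwich. It is isometric to $N$ by Theorem A. ∎

### 5.2. Compactness

We use the following inequality. Harmonic maps are taken isotopic to the identity, and their energy is $E=\frac12\int|df|^2$.

**Theorem 5.2** (Minsky [Min, Theorem 7.2]). *There is $C_0=C_0(\Sigma)$ with the following property. If $E$ is the energy of the harmonic map from a conformal structure $X$ to a hyperbolic metric $h$, then some simple closed curve $\gamma$ satisfies*
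$$\ell_h(\gamma)^2\ge(2E-C_0)\operatorname{Ext}_X(\gamma).$$

**Proposition 5.3.** *Let $(g_0^s,g_1^s)$, $s\in[0,1]$, be a piecewise smooth path of pairs of admissible metrics with $\lambda(g_0^s,g_1^s)<1$. Then the critical points of the associated functions $G_s$ lie in a compact subset of $\mathcal T$.*

*Proof.* By continuity, $\lambda(g_0^s,g_1^s)\le c<1$ for all $s$. By Proposition 2.8(2), a critical point of $G_s$ has the form $k(M)$, for a spacetime $M$ containing expanding surfaces with metrics $g_0=g_0^s$ and $g_1=g_1^s$.

By Lemma 2.2 and (2.5), all simple closed curves satisfy
$$\ell_{I_*}(\gamma)\le\ell_{g_0}(\gamma)\le c\,\ell_{g_1}(\gamma).\tag{5.2}$$
In particular $h=h(M)$ stays in a compact set.

Let $X$ be the conformal structure of $h(b_*\cdot,\cdot)$. By Theorem 2.3 the identity $X\to h$ is harmonic. Its energy is $E=\frac12\int\operatorname{tr}b_*\,dA_h$. Since $\det b_*=1$, we also have
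$$k(v,v)=h(J_Xv,J_Xv),\tag{5.3}$$
where $J_X$ is the complex structure of $X$.

It suffices to bound $E$. Indeed, fix a simple closed curve $\delta$ and integrate the $k$-lengths of the equidistant curves in its $h$-collar. This gives $\ell_k(\delta)\le C(\delta)E$, and such bounds for a finite filling family of curves confine $k$ to a compact set.

Let $\gamma$ be given by Theorem 5.2. The complement of a finite graph in $X$ is conformally a cylinder $(\mathbb R/\mathbb Z)\times(0,\mathsf m)$ homotopic to $\gamma$, with $\mathsf m=1/\operatorname{Ext}_X(\gamma)$; see [Str]. In its coordinates $(x,y)$, put
$$E_x=\iint h(\partial_x,\partial_x)\,dx\,dy,\qquad E_y=\iint h(\partial_y,\partial_y)\,dx\,dy.$$
By the Cauchy–Schwarz inequality,
$$2E-C_0\le\mathsf m\,\ell_h(\gamma)^2\le E_x=2E-E_y.$$
Hence $E_y\le C_0$ and $E_x\le\mathsf m\,\ell_h(\gamma)^2+C_0$.

Assume $2E>C_0$, and set $\epsilon^2=C_0/(2E-C_0)$. The mean $h$-length of the circles $y=\text{const}$ is at most
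$$\sqrt{E_x/\mathsf m}\le(1+\epsilon)\,\ell_h(\gamma).$$
By (5.3), their mean $k$-length is at most
$$\sqrt{E_y/\mathsf m}\le\epsilon\,\ell_h(\gamma).$$
Now average Proposition 2.9 over these circles and use (5.2). We obtain
$$\ell_{g_1}(\gamma)\le(1+C'\epsilon)\,\ell_{I_*}(\gamma)\le(1+C'\epsilon)\,c\,\ell_{g_1}(\gamma),$$
with $C'$ independent of $s$ and of the critical point. So $\epsilon$ is bounded below, and $E$ is bounded above. ∎

### 5.3. The degree argument

*Proof of Theorem C.* We first observe that the space of admissible metrics is path connected. If $h$ is hyperbolic, then $e^{2u}h$ is admissible exactly when $1+\Delta_hu>-\kappa e^{2u}$. This condition is convex in $u$ and holds for negative constants, and the space of hyperbolic metrics is connected.

Suppose that $\lambda(g_0,g_1)<1$. Multiplying $g_0$ by a constant smaller than one preserves both admissibility and this inequality. Once $g_0$ is small enough, we can move both metrics along prescribed paths, up to the scale of $g_0$, while keeping $\lambda<1$.

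In this way we join $(g_0,g_1)$ to a pair $(r_0^2h,r_1^2h)$, with $h$ hyperbolic and $0<r_0<r_1<1$. The last pair bounds a sandwich in the Fuchsian spacetime, which is $-dt^2+t^2h$ for $\kappa=0$ and $-dt^2+\cos^2(t)h$ for $\kappa=-1$. Choose $K_*$ below all the curvatures along the path.

For the last pair, every critical point of $G$ gives a spacetime containing both surfaces, by Proposition 2.8(2). These surfaces bound a sandwich by Lemma 2.2, and this sandwich is the Fuchsian one by Theorem A. Together with Proposition 5.1, this shows that $G$ has exactly one critical point, which is a non-degenerate minimum.

Identify $\mathcal T$ with a Euclidean space. The gradient of $G$ then has degree one on every large ball. By Proposition 5.3, this degree is constant along the path. So the function $G$ of the original pair has a critical point, and Proposition 2.8(2) proves (1).

For (2), assume that $\max K_{g_0}<\min K_{g_1}$. By Lemma 2.2, in any spacetime containing both surfaces they are separated by a leaf $F_K$, with $S_0$ in the past. So they bound a sandwich. Then $\lambda(g_0,g_1)<1$ by (2.5), and uniqueness follows from Theorem A. The converse implication is (1). ∎

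## 6. Geometric interpretations

*Proof of Corollary D.* The map is smooth and equivariant. For $g_i=h_i/|K_i|$ we have
$$\lambda(g_0,g_1)=\sqrt{K_1/K_0}\;e^{d_{Th}(h_1,h_0)}.$$
By Theorem C(2), the map is a bijection onto the stated domain.

It remains to show that it is an immersion. Let $M_s$ be a path along which $h_0$ and $h_1$ are constant to first order. The point $k(M_s)$ is critical for the corresponding function $G_s$, and $G_s$ is constant to first order. Since the critical point is non-degenerate by Proposition 5.1, $k(M_s)$ is constant to first order. Finally $M_s=M(h_0/|K_0|,k(M_s))$ depends smoothly on $h_0$ and $k$, so it is constant to first order as well. ∎

*Proof of Corollary E.* Take $\kappa=0$, $g_0=L^{-2}g'$ and $g_1=g$. The two lower bounds on $L$ say precisely that $\lambda(g_0,g_1)<1$ and $\max K_{g_0}<\min K_{g_1}$. By Theorem C(2), these metrics bound a flat sandwich. By (2.5), the flow along the normal lines of a foliation gives a contracting diffeomorphism $(\Sigma,g)\to(\Sigma,L^{-2}g')$ isotopic to the identity. ∎
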